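\documentclass[10pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\def\T{\mathcal{T}}
\def\M{\mathcal{M}}
\def\PMF{\mathcal{PMF}}
\def\MF{\mathcal{MF}}
\def\UE{\mathcal{UE}}
\def\Gr{\mathcal{G}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\e{\epsilon}
\def\Mod{\textup{Mod}}
\def\Stab{\textup{Stab}}
\def\vol{\textup{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Brownian motion on Teichm\"uller space and singularity of harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Teichm\"uller space carries several canonical Riemannian metrics, among them the Weil--Petersson, K\"ahler--Einstein and Bergman metrics. We show that Brownian motion for each of these converges to the Thurston boundary, and that in complex dimension at least two its harmonic measure is singular with respect to Lebesgue measure. The same holds for every mapping class group invariant Riemannian metric bi-Lipschitz to the Teichm\"uller metric. In all these cases the Hausdorff dimension of harmonic measure is strictly smaller than the dimension of the boundary. We obtain the same dimension drop for all non-elementary random walks on the mapping class group with finite first moment in the word metric, strengthening the singularity theorem of Gadre, Maher and Tiozzo.
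\end{abstract}

\tableofcontents

\section{Introduction}

Consider first the once-punctured torus. Its Teichm\"uller space is the hyperbolic plane, and its Thurston boundary is the circle at infinity. The Teichm\"uller, Weil--Petersson, K\"ahler--Einstein and Bergman metrics all lie in one conformal class, so their Brownian motions differ only by a change of clock. A Brownian path converges to the circle, and the law of the limit point, the \emph{harmonic measure}, is in the Lebesgue class. A finitely supported random walk on $SL(2,\mathbb{Z})$ behaves differently: it winds around the cusp less than a Lebesgue-typical geodesic does, and its harmonic measure is singular \cite{GL}.

Gadre \cite{Ga} and Gadre, Maher and Tiozzo \cite{GMT} showed that the second half of this picture holds for mapping class groups in general. In this paper we show that the first half fails whenever Teichm\"uller space has complex dimension greater than one.

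\subsection{Brownian motion}

Let $S$ be an orientable surface of finite type, let $\T$ be its Teichm\"uller space, and let $h$ be the real dimension of $\T$. The Thurston boundary $\PMF$ is a sphere of dimension $h-1$. Its piecewise projective structure determines a Lebesgue measure class and a notion of Hausdorff dimension.

We call a smooth Riemannian metric on $\T$ \emph{comparable} if it is invariant under $\Mod(S)$ and bi-Lipschitz to the Teichm\"uller metric. McMullen's metric is comparable \cite{McM}, and so are the K\"ahler--Einstein, Bergman and Ricci metrics \cite{LSY,Ye}. The Weil--Petersson metric is not, since it is incomplete.

\begin{theorem}\label{main}
Suppose that $\T$ has complex dimension at least two, and let $\sigma$ be either a comparable metric or the Weil--Petersson metric. Then Brownian motion on $(\T,\sigma)$ converges almost surely to a uniquely ergodic point of $\PMF$, and its harmonic measure is singular with respect to Lebesgue measure. Moreover, the harmonic measure is carried by a set of Hausdorff dimension strictly less than $h-1$.
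\end{theorem}

For closed manifolds of negative curvature, harmonic and visual measure are expected to be equivalent only in the locally symmetric case. For surfaces, rigidity theorems of this kind are due to Katok \cite{Ka} and Ledrappier \cite{Le}. Theorem \ref{main} is the counterpart of this principle for moduli space. For comparable metrics it assumes nothing about curvature or about the complex structure.

Masur \cite{Ma95} and Kaimanovich and Masur \cite{KM2} studied the boundary behaviour of a discrete time process on $\T$. As far as we know, the measure class was not previously determined for any of the Brownian motions in Theorem \ref{main}. The method of \cite{GMT} does not reach them. It requires a finite first moment in the word metric, which fails for Brownian motion already on the modular surface.

Finite moments in the Teichm\"uller metric do not force singularity either. Eskin and Rafi \cite{ER} have constructed random walks on $\Mod(S)$ with an exponential Teichm\"uller moment whose harmonic measure is in the Lebesgue class. Theorem \ref{main} shows that no such walk comes from discretizing one of the Brownian motions above. We do not treat arbitrary invariant metrics.

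\subsection{Random walks on mapping class groups}

The last assertion of Theorem \ref{main} comes from a general dichotomy. We call a probability measure on $\Mod(S)$ \emph{non-elementary} if the semigroup generated by its support is a non-elementary subgroup.

\begin{theorem}\label{dichotomy}
Suppose that $\T$ has complex dimension at least two. Let $\mu$ be a non-elementary probability measure on $\Mod(S)$ with finite first moment in the Teichm\"uller metric. Then its harmonic measure is either absolutely continuous, or carried by a set of Hausdorff dimension strictly less than $h-1$.
\end{theorem}

The first alternative occurs, by \cite{ER}. The singularity theorem of \cite{GMT} excludes it when $\mu$ has finite first moment in the word metric. This gives the following.

\begin{corollary}
For every non-elementary $\mu$ with finite first moment in the word metric, the harmonic measure is carried by a set of Hausdorff dimension strictly less than $h-1$.
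\end{corollary}

The proof does not give an explicit value for the gap.

\subsection{The case of the five-punctured sphere}

We describe the mechanism informally in a first example. Let $\alpha$ be a curve on the five-punctured sphere, let $D$ be the Dehn twist about $\alpha$, and let $\phi$ be pseudo-Anosov on the four-holed sphere cut off by $\alpha$. Write $|g|$ for the Teichm\"uller distance by which $g$ moves a basepoint, and let $\kappa=\lim|\phi^k|/k$.

The region where $\alpha$ is short resembles a product with the \emph{sup} metric \cite{Mi96b}. So an exponential amount of twisting can be added to $\phi^k$ at no cost:
\[ |\phi^kD^m|\approx k\kappa \qquad\text{for all } |m|\le e^{k\kappa}. \]
Each of these elements is an approximate midpoint between $1$ and $\phi^{2k}$.

Suppose that the harmonic measure of a comparable metric were absolutely continuous. We shall deduce that the probability of visiting an element $g$ of the stabilizer of $\alpha$ is roughly $e^{-h|g|}$. The paths from $1$ to $\phi^{2k}$ through any one midpoint then account for essentially the whole probability of reaching $\phi^{2k}$. There are exponentially many midpoints, and a path has time to visit only linearly many. This is a contradiction.

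Comparing hitting probabilities with distances is a familiar route to singularity; see Blach\`ere, Ha\"issinsky and Mathieu \cite{BHM} and Kim and Zimmer \cite{KZ}. An abundance of geodesics is used to rule out such comparisons for word metrics in \cite{GMM,DG}. Our main task is the lower bound on hitting probabilities, in a space which is not hyperbolic and for a process which travels far into the thin part. It is a weak substitute for Ancona's inequality \cite{An}, and it uses the continuity of Brownian paths.

\subsection{Outline of the paper}

Section \ref{s:prelim} collects the Teichm\"uller theory that we need. In Section \ref{s:discrete} we extract a random walk from Brownian motion and prove convergence to the boundary. Section \ref{s:green} estimates the Green function of this walk, assuming absolute continuity. Section \ref{s:sing} derives a contradiction, first for comparable metrics and then for the Weil--Petersson metric. Theorem \ref{dichotomy} is proved in Section \ref{s:dim}.

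\subsection{Notation}

Throughout, $h\ge4$. We let $G$ be $\Mod(S)$ modulo the finite kernel of its action on $\T$, and $\M=G\backslash\T$. Analysis on the orbifold $\M$ may be carried out on a finite manifold cover. Distances $d$, balls $B(y,r)$ and segments $[y,y']$ always refer to the Teichm\"uller metric. We fix a point $o\in\T$ with trivial stabilizer, and put $|g|=d(o,go)$. We also fix a simple closed curve $\alpha$, with Dehn twist $D$.

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

\section{Preliminaries from Teichm\"uller theory}\label{s:prelim}

Sections \ref{s:ext} and \ref{s:metrics} recall known results. In Sections \ref{s:axis} and \ref{s:count} we derive some consequences of Minsky's contraction theorem.

\subsection{Extremal length and Lebesgue measure}\label{s:ext}

For $\xi\in\MF$ and $y\in\T$, let $\|\xi\|_y$ be the square root of the extremal length of $\xi$ on $y$. By Kerckhoff \cite{Ke} and Gardiner and Masur \cite{GM},
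\begin{equation}\label{e:ker}
e^{d(x,y)}=\sup_\xi\frac{\|\xi\|_x}{\|\xi\|_y},\qquad \|\xi\|_y=\sup_\eta\frac{i(\eta,\xi)}{\|\eta\|_y}.
\end{equation}
We identify $\PMF$ with $\{\|\xi\|_o=1\}$, so that $i\le1$ on $\PMF\times\PMF$.

The geodesic rays from a given point are parametrized continuously by their \emph{directions} in $\PMF$. Along the ray with direction $\xi$, the norm of $\xi$ is multiplied by $e^{-s}$ after time $s$. If $\eta_y$ is the direction of a ray from $o$ through $y$, then \eqref{e:ker} gives
\begin{equation}\label{e:lower}
\|\xi\|_y\ge e^{d(o,y)}\,i(\eta_y,\xi).
\end{equation}
Let $\UE\subset\PMF$ be the set of minimal uniquely ergodic foliations. If $\xi\in\UE$ and $i(\xi,\eta)=0$, then $\eta=\xi$. Two distinct points of $\UE$ are joined by a unique geodesic.

Coning off Thurston's measure on $\MF$ and normalizing gives a probability measure $\lambda$ on $\PMF$ in the Lebesgue class. Thurston's measure is invariant and homogeneous of degree $h$, so
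\begin{equation}\label{e:conf}
d(g\lambda)(\xi)=\|\xi\|_{go}^{-h}\,d\lambda(\xi).
\end{equation}
In particular $\lambda(gV)\ge e^{-h|g|}\lambda(V)$ for every Borel set $V$, and the measure
\[ dJ_0(\eta,\xi)=i(\eta,\xi)^{-h}\,d\lambda(\eta)\,d\lambda(\xi) \]
is $G$-invariant. It is ergodic, by Masur \cite{Ma82} and Veech \cite{Ve}.

We metrize $\PMF$ using Dehn--Thurston coordinates. Intersection number is Lipschitz on bounded sets in these coordinates \cite{Re,LSt}. By \eqref{e:ker}, the function $\|\cdot\|_y$ is then Lipschitz with constant $\lesssim e^{d(o,y)}$. A ball of small radius $r$ in $\PMF$ has $\lambda$-measure $\asymp r^{h-1}$.

\subsection{Projection to an axis}\label{s:axis}

Fix a pseudo-Anosov axis $a\colon\mathbb{R}\to\T$, and let $\psi^\pm\in\UE$ be the directions of its two ends. For $y\in\T$, choose $\pi(y)\in\mathbb{R}$ so that $a(\pi(y))$ is a point of the axis closest to $y$.

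\begin{proposition}\label{contr}
There is a constant $b\ge 1+d(o,a(0))$ with the following properties.
\begin{enumerate}
\item If $d(y,y')\le\max\{1,d(y,a)\}$, then $|\pi(y)-\pi(y')|\le b$.
\item If $\pi(y')-\pi(y)\ge b$, then $[y,y']$ passes within $b$ of $a(s)$ for every $s\in[\pi(y),\pi(y')]$.
\item $|\pi(zo)|\le b$ for every $z\in\Stab(\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first two statements are Minsky's contraction theorem \cite{Mi96a} and its standard consequence for geodesics. Teichm\"uller geodesics project to uniform unparametrized quasigeodesics in the curve complex \cite{MM}. The curve $\alpha$ has the same length at $o$ and at $zo$, so $[o,zo]$ projects into a fixed bounded set. The projection of $a(s)$ leaves every bounded set as $|s|\to\infty$. The third statement therefore follows from the second.
\end{proof}

For $W>0$, define the half-spaces $H^+_W=\{\pi>W\}$ and $H^-_W=\{\pi<-W\}$.

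\begin{lemma}\label{nbhd}
For every $W>0$ there are neighbourhoods $V_W^\pm$ of $\psi^\pm$ and a constant $c_W>0$ such that
\[ \|\xi\|_y\ge c_W\,e^{d(o,y)}\qquad\text{for all }\xi\in V_W^\pm\text{ and }y\notin H_W^\pm. \]
\end{lemma}

\begin{proof}
We treat the sign $+$. If the statement fails, there are $\xi_n\to\psi^+$ and points $y_n$ with $\pi(y_n)\le W$ and $\|\xi_n\|_{y_n}e^{-d(o,y_n)}\to0$. In particular $d(o,y_n)\to\infty$.

Let $\eta_n$ be the direction of the ray from $a(0)$ through $y_n$. As in \eqref{e:lower}, we get $i(\eta_n,\xi_n)\to0$, and hence $\eta_n\to\psi^+$. The segments $[a(0),y_n]$ therefore converge to the positive half of the axis, and
\[ d(y_n,a(W+2b))-d(y_n,a(W))\to-2b. \]
But $[y_n,a(W+2b)]$ passes within $b$ of $a(W)$, so this difference is non-negative.
\end{proof}

\begin{lemma}\label{disjoint}
If $z\in\Stab(\alpha)$ and $|z|>6b$, then the sets $\{\pi\le-2b\}$ and $z\{\pi\ge2b\}$ are disjoint.
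\end{lemma}

\begin{proof}
Suppose that $y$ lies in both. Since $\pi(zo)\ge-b$, the segment $[y,zo]$ passes within $b$ of $a(-b)$, and so within $3b$ of $o$. Thus $d(y,zo)\ge d(y,o)+|z|-6b$. The same argument applied to $[z^{-1}o,z^{-1}y]$ gives $d(y,o)\ge d(y,zo)+|z|-6b$. Adding the two inequalities gives $|z|\le6b$.
\end{proof}

\subsection{Counting orbit points}\label{s:count}

Much finer counting results are proved in \cite{ABEM}. The two bounds we need follow from Sullivan's shadow argument.

\begin{lemma}\label{count}
We have $\#\{g:|g|\le t\}\lesssim e^{ht}$. If $K\subset\UE$ is compact with $\lambda(K)=0$, and $A>0$ is fixed, then the set
\[ N_t(K,A)=\{g:\ |g|\le t+A,\ \text{ and } \|\xi\|_{go}\le e^{A-t}\text{ for some }\xi\in K\} \]
has $o(e^{ht})$ elements as $t\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $\pi(g^{-1}o)\le0$, and let $\xi\in V_b^+$. The norm of $\xi$ tends to zero along the ray from $g^{-1}o$ with direction $\xi$. By Lemma \ref{nbhd} this ray enters $H_b^+$, so it passes within $2b$ of $o$. Put $S_g=gV_b^+$ in this case, and $S_g=gV_b^-$ if $\pi(g^{-1}o)>0$.

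In both cases $\lambda(S_g)\gtrsim e^{-h|g|}$, and every ray from $o$ with direction in $S_g$ passes within $2b$ of $go$. The sets $S_g$ with $|g|$ in a given unit interval therefore overlap with bounded multiplicity. This proves the first bound.

Now let $g\in N_t(K,A)$, so that $|g|\ge t-A$. Every $\eta\in S_g$ satisfies $\|\eta\|_{go}\le e^{4b+A-t}$. By \eqref{e:ker}, the set $S_g$ is contained in
\[ O_t=\{\eta:\ \min_{\xi\in K}i(\xi,\eta)\le e^{4b+2A-2t}\}. \]
Hence $\#N_t(K,A)\lesssim\lambda(O_t)e^{ht}$. Since $K\subset\UE$, the sets $O_t$ decrease to $K$, and so $\lambda(O_t)\to0$.
\end{proof}

\subsection{The metrics near infinity}\label{s:metrics}

The Deligne--Mumford compactification of $\M$ is covered by finitely many orbifold charts with plumbing coordinates $(e^{2\pi i\tau_1},\dots,e^{2\pi i\tau_k},s)$. The Dehn twist about the $j$-th pinched curve acts by $\tau_j\mapsto\tau_j+1$. Writing $y_j=\operatorname{Im}\tau_j$, the Teichm\"uller and Weil--Petersson metrics satisfy
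\begin{equation}\label{e:models}
\|\cdot\|_{T}^2\asymp\sum_j\frac{|d\tau_j|^2}{y_j^2}+|ds|^2,\qquad
\|\cdot\|_{WP}^2\asymp\sum_j\frac{|d\tau_j|^2}{y_j^3}+|ds|^2.
\end{equation}
See \cite{McM,LSY} for the first estimate and \cite{Ma76} for the second.

It follows that for each metric $\sigma$ in Theorem \ref{main} there is a smooth positive function $\Lambda$ on $\M$ with
\begin{equation}\label{e:energy}
\|\cdot\|_T\le\Lambda\|\cdot\|_\sigma\qquad\text{and}\qquad\int_\M\Lambda^2\,d\vol_\sigma<\infty.
\end{equation}
We take $\Lambda$ constant for a comparable metric, and $\Lambda^2\asymp1+\sum y_j$ for the Weil--Petersson metric.

Finally, McMullen's metric on $\T$ has bounded sectional curvature, and its injectivity radius is bounded below \cite{McM}.

\section{From Brownian motion to random walks}\label{s:discrete}

In Section \ref{s:rw} we recall what is known about random walks. In Section \ref{s:ls} we apply this to the Lyons--Sullivan discretization of Brownian motion. Section \ref{s:unif} contains the further estimates available for comparable metrics.

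\subsection{Random walks}\label{s:rw}

Let $\mu$ be a non-elementary probability measure on $G$ with $\sum\mu(g)|g|<\infty$. Let $(w_n)_{n\in\mathbb{Z}}$ be the two-sided random walk, with $w_0=1$ and independent increments $w_{n-1}^{-1}w_n$ of law $\mu$. We write
\[ \Gr(g)=\sum_{n\ge0}\mu^{*n}(g) \]
for its Green function.

\begin{theorem}[Kaimanovich--Masur \cite{KM}, Tiozzo \cite{Ti}]\label{KMT}
Almost surely, $w_no$ converges as $n\to\pm\infty$ to distinct points $\xi^\pm\in\UE$. The law $\nu$ of $\xi^+$ is non-atomic, and it is the unique $\mu$-stationary probability measure on $\PMF$. There is a constant $\ell>0$ such that, almost surely, $w_no$ lies within $o(n)$ of the point at time $\ell n$ on the ray from $o$ with direction $\xi^+$.
\end{theorem}

The absolutely continuous and singular parts of $\nu$ are both stationary, so by uniqueness one of them vanishes.

Define the \emph{height} of $g\in G$ to be $\beta(g)=-\log\|\xi^+\|_{go}$. The differences $\beta(w_{n+1})-\beta(w_n)$ form a stationary ergodic sequence, and $|\beta(w_1)|\le|w_1|$. By Theorem \ref{KMT} their mean is $\ell$, so
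\begin{equation}\label{e:height}
\beta(w_n)/n\to\ell\qquad\text{as }n\to\pm\infty.
\end{equation}
Let $\gamma$ be the geodesic from $\xi^-$ to $\xi^+$, parametrized so that $\|\xi^+\|_{\gamma(s)}=e^{-s}$. If $go$ lies within $R$ of $\gamma$, then it lies within $2R$ of $\gamma(\beta(g))$.

\subsection{Discretization}\label{s:ls}

Let $\sigma$ be a smooth invariant metric satisfying \eqref{e:energy}. A change of clock does not affect the limit of a path, so we work with the diffusion $X_t$ generated by $\Lambda^{-2}\Delta_\sigma$. It is symmetric with respect to $m=\Lambda^2\vol_\sigma$, and $m(\M)<\infty$. In this subsection gradients are measured in the metric $\Lambda^2\sigma$, so that Teichm\"uller distance functions have gradient of norm at most one.

The compactly supported functions $(1-d(\cdot,Go)/R)_+$ on $\M$ converge to $1$ and have energy at most $m(\M)/R^2$. Hence the diffusion on $\M$ is recurrent.

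We now recall the construction of Lyons and Sullivan \cite{LS}, in the form given by Ballmann and Ledrappier \cite{BL}. Let $U\subset B(o,1/2)$ be a small smooth ball about $o$ whose translates have disjoint closures. Let $F\subset U$ be a compact superlevel set of the Green function of $U$ with pole at $o$. For $y\in gU$, let $\varepsilon_y$ be the exit distribution from $gU$. By Harnack's inequality there is $\theta\in(0,1)$ such that $\varepsilon_y\ge\theta\varepsilon_{go}$ for all $y\in gF$.

Start the diffusion at $o$, and let $T_0$ be its exit time from $U$. From then on we perform successive \emph{trials}. In a trial the path runs until it hits some translate $gF$, at a point $y$, and continues until it leaves $gU$, at a point $y'$. Using an independent coin, we accept the trial with probability $\theta\,(d\varepsilon_{go}/d\varepsilon_y)(y')$. Given everything up to the arrival at $y$, the trial is accepted with probability $\theta$, and in that case $y'$ has law $\varepsilon_{go}$.

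Let $T_n$ be the end of the $n$-th accepted trial, and let $w_n$ be its group element. Then $(w_n)$ is a random walk on $G$, whose step distribution $\mu$ has full support. By the choice of $F$, the Green function of the diffusion between $o$ and $go$ is a constant multiple of $\Gr(g)$ for $g\ne1$. This implies that $\mu$ is symmetric \cite{BL}. Since $G$ is non-amenable, convolution by $\mu$ has norm $\rho<1$ on $\ell^2(G)$.

Let $p(y,g)$ be the probability that the diffusion started at $y$ hits $gF$. For $g\neq1$ the first visit to $gF$ belongs to a trial, so
\begin{equation}\label{e:pG}
\theta\,p(o,g)\le\Gr(g).
\end{equation}

\begin{proposition}\label{conv}
The measure $\mu$ has finite first moment in the Teichm\"uller metric. Almost surely, $X_t$ converges in the Thurston compactification to the limit $\xi^+$ of the random walk.
\end{proposition}

\begin{proof}
The Green function of the complement of $F$ in $\M$ is bounded away from its pole, and $m(\M)$ is finite. So the expected duration of a trial is bounded, and $\E T_1<\infty$.

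We bound the exit time $T^R$ from $B(o,R)$ by a standard weighted energy estimate. Put $s=h+2$ and $u(y)=\E_y e^{-3s^2T^R}$. Then $0\le u\le1$, and $\Lambda^{-2}\Delta_\sigma u=3s^2u$ in the ball. Let
\[ \chi=\big(e^{-sd(o,\cdot)}-e^{-s(R-1)}\big)_+ . \]
Integration by parts gives
\[ 3s^2\int\chi^2u^2\,dm\le\int|\nabla\chi|^2u^2\,dm\le2s^2\int\chi^2u^2\,dm+2s^2e^{-2s(R-1)}m(B(o,R)). \]
An orbit point $go$ closest to a point of $B(o,R)$ has $|g|\le2R$, so $m(B(o,R))\lesssim e^{2hR}$ by Lemma \ref{count}. Harnack's inequality near $o$ now gives $u(o)\lesssim e^{-2R}$. Therefore
\[ \P\Big(\sup_{t\le T_1}d(o,X_t)\ge R\Big)\le\P(T_1>R/3s^2)+e^Ru(o), \]
and the right side is integrable in $R$. In particular $\E|w_1|<\infty$.

The variables $\sup\{d(w_no,X_t):T_n\le t\le T_{n+1}\}$ are identically distributed and integrable, so they are $o(n)$ almost surely. By \eqref{e:ker} and \eqref{e:height}, it follows that $\|\xi^+\|_{X_t}\to0$. The hyperbolic length of $\xi^+$ on $X_t$ is $\lesssim\|\xi^+\|_{X_t}$. Hence every accumulation point of the path lies in $\PMF$ and has zero intersection number with $\xi^+$. Since $\xi^+\in\UE$, the path converges to $\xi^+$.
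\end{proof}

Thus the harmonic measure of Brownian motion started at $o$ is $\nu$. By Harnack's inequality, neither the almost sure convergence nor the measure class depends on the starting point.

\subsection{Uniform estimates}\label{s:unif}

\begin{lemma}\label{unif}
If $\sigma$ is comparable, there is a constant $C_0$ with the following properties.
\begin{enumerate}
\item $p(y,g)\ge e^{-C_0(1+d(y,go))}$ for all $y$ and $g$.
\item $p(y,g)\le e^{C_0(1+d(o,y))}\,p(o,g)$ whenever $d(o,y)\le|g|-2$.
\item For every $n\ge1$, with probability at least $1-e^{-n}$, the path $X_{[T_0,T_n]}$ can be cut into at most $C_0n$ arcs of diameter at most $1$.
\end{enumerate}
In particular, $|w_1|$ has an exponential tail.
\end{lemma}

\begin{proof}
The operator $\Delta_\sigma$ is uniformly elliptic, in divergence form, with respect to McMullen's metric, which has bounded geometry. So Harnack's inequality holds on unit balls with a uniform constant. Moreover, there is $t_0>0$ such that from every point $y$ the diffusion stays in $B(y,1/2)$ for time $t_0$ with probability at least $1/2$; see \cite{SC}.

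The function $p(\cdot,g)$ is harmonic off $gF$, and it is bounded below on $B(go,2)$ independently of $g$. Applying Harnack's inequality along $[y,go]$ gives (1), and applying it along $[o,y]$ gives (2).

By \eqref{e:models}, the space $\M$ is covered by finitely many charts which are bi-Lipschitz to products of hyperbolic cusps and Euclidean discs. Each factor satisfies the $L^2$ Poincar\'e inequality. Hence so does each product, and so does $\M$. The bottom of the Dirichlet spectrum of the complement of $F$ in $\M$ is therefore positive. Trials start on a compact subset of $\M$, so their durations have a uniformly bounded exponential moment, conditionally on the past.

We now apply the exponential Chebyshev inequality three times. For suitable constants $A_1,A_2,A_3$, each of the following events fails with probability at most $e^{-n}/3$:
\begin{itemize}
\item at least $n$ of the first $A_1n$ trials are accepted;
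\item these trials last at most $A_2n$ in total;
\item during a time $A_2n$, the path makes fewer than $A_3n$ successive displacements of size $1/2$.
\end{itemize}
This proves (3).
\end{proof}

\section{The Green function}\label{s:green}

In this section $\mu$ is the measure constructed in Section \ref{s:ls}, and \emph{we assume that $\nu$ is absolutely continuous}. Section \ref{s:traj} introduces a measure on bi-infinite trajectories. In Section \ref{s:upper} we identify the distribution of their endpoints, and bound $\Gr$ from above. Section \ref{s:low} gives a lower bound on $\Stab(\alpha)$.

\subsection{Trajectories}\label{s:traj}

The following construction goes back to Hunt \cite{Hu}. The pieces $w_n^{-1}X_{[T_n,T_{n+1}]}$ form a stationary sequence, which we extend to all $n\in\mathbb{Z}$. This gives a two-sided continuous path, marked by a two-sided random walk. Let $\P_x$ be its law when $w_0=x$. Since $\mu$ is symmetric, the endpoints $\xi^-$ and $\xi^+$ are independent under $\P_x$, and both have law $x\nu$.

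The measure $\mathbf{P}=\sum_{x\in G}\P_x$ is invariant under $G$ and under the shift of indices. A \emph{trajectory} is an orbit of the shift. By transience the shift has a measurable fundamental domain, and restricting $\mathbf{P}$ to it defines a $G$-invariant measure $Q$ on trajectories.

We use $Q$ through the following rule. Let $E$ be a set of trajectories and $E_0$ a set of paths. If every trajectory in $E$ has at least one representative in $E_0$, then
\begin{equation}\label{e:rule}
Q(E)\le\mathbf{P}(E\cap E_0).
\end{equation}
If every trajectory in $E$ has at most one such representative, the opposite inequality holds.

The strong Markov property holds under $Q$ at the first visit to a compact subset of $\T$. To see this, choose the representative for which that visit occurs in $[T_0,T_1)$, and use the strong Markov property under each $\P_x$.

Let $J$ be the image of $Q$ under the map $(\xi^-,\xi^+)$.

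\subsection{The upper bound}\label{s:upper}

\begin{proposition}\label{upper}
We have $J=cJ_0$ for some $c\in(0,\infty)$. The density $d\nu/d\lambda$ is bounded, and
\[ \Gr(g)\lesssim e^{-h|g|}\qquad\text{for all }g\in G. \]
\end{proposition}

\begin{proof}
The measure $J$ is non-zero, $G$-invariant and absolutely continuous with respect to $J_0$. By ergodicity its density is a constant $c\in(0,\infty]$.

Let $A$ be the set of pairs whose geodesic meets $B(o,R)$, with $R$ so large that $J_0(A)>0$. By \eqref{e:height}, almost every trajectory has a representative with $\beta(w_0)\le0<\beta(w_1)$. Apply \eqref{e:rule}, and translate each path by $g=w_0^{-1}$. This gives
\[ J(A)\le\E\,\#\{g:\ d(go,\gamma)\le R,\ 0\le\beta(g)<\beta(w_1)\}\lesssim\E(1+|w_1|)<\infty. \]
Hence $c<\infty$.

A trajectory has at most one representative in which time $0$ is the last visit to $1$. Decomposing the forward walk at its last visit to $1$, we obtain $J\ge(\nu\times\nu)/\Gr(1)$. So the density $f=d\nu/d\lambda$ satisfies
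\[ f(\eta)f(\xi)\,i(\eta,\xi)^h\lesssim1 \]
almost everywhere. The function $I(\xi)=\int i(\eta,\xi)^h\,d\nu(\eta)$ is continuous. It is positive, because $\nu$ is non-atomic and carried by $\UE$. Integrating over $\eta$ shows that $f$ is bounded.

By the Markov property at the first visit to $g$, we have $\nu\ge(\Gr(g)/\Gr(1))\,g\nu$. Hence $\Gr(g)\,\nu\lesssim g^{-1}\lambda$. Put $\eta=\eta_{g^{-1}o}$, and integrate $i(\eta,\cdot)^h$ against both sides. By \eqref{e:lower} and \eqref{e:conf}, we get $\Gr(g)I(\eta)\lesssim e^{-h|g|}$.
\end{proof}

\subsection{The lower bound}\label{s:low}

\begin{proposition}\label{low}
Suppose that $\sigma$ is comparable, and let $\delta>0$. Then
\[ \Gr(z)\ge e^{-(h+\delta)|z|} \]
for all $z\in\Stab(\alpha)$ with $|z|$ sufficiently large.
\end{proposition}

\begin{proof}
Write $L=|z|$, and fix $\e\in(0,1/10)$. Let $W\ge4b$, to be chosen in Step 3, and abbreviate $H^\pm=H_W^\pm$ and $V^\pm=V_W^\pm$. Constants denoted $C_W$ may depend on $W$. The constants $K_1,K_2,K_3$ below do not.

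Let $E$ be the set of trajectories with $\xi^-\in V^-$ and $\xi^+\in zV^+$. Since $J=cJ_0\ge c\,\lambda\times\lambda$,
\begin{equation}\label{e:QE}
Q(E)\ge C_W^{-1}e^{-hL}.
\end{equation}
We shall show that most of these trajectories pass within $2\e L$ of both $o$ and $zo$.

Since $d\nu/d\lambda$ is bounded, Lemma \ref{nbhd} and \eqref{e:conf} give
\begin{equation}\label{e:decay}
g\nu(V^\pm)\le C_We^{-h|g|}\qquad\text{whenever }go\notin H^\pm.
\end{equation}
By martingale convergence, $w_{-n}\nu(V^-)$ and $w_n\nu(zV^+)$ tend to $1$ almost everywhere on $E$. So the walk lies in $H^-$ in the distant past, and in $zH^+$ in the distant future. These two sets are disjoint, by Lemma \ref{disjoint}.

\medskip\noindent\emph{Step 1: the walk comes within $O(L)$ of $o$.}
Consider the trajectories in $E$ for which $|w_n|\ge R$ for all $n$. Almost every one has a representative with $w_{-1}o\in H^-$ and $w_0o\notin H^-$. There are two cases.

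Suppose that $w_0=x$ satisfies $\pi(xo)\le-2b$. Then $xo$ lies in neither $H^-$ nor $zH^+$, and \eqref{e:decay} gives
\[ \P_x(E)=x\nu(V^-)\,x\nu(zV^+)\le C_We^{hL-2h|x|}. \]
By Lemma \ref{count}, the sum over such $x$ with $|x|\ge R$ is at most $C_We^{hL-hR}$.

Suppose instead that $\pi(w_0o)>-2b$. By Proposition \ref{contr}, the segment $[w_{-1}o,w_0o]$ passes within $4b$ of $o$, so its length is at least $R-4b$. A segment of length $s$ passes within $4b$ of $\lesssim1+s$ orbit points. The $\mathbf{P}$-measure of these paths is therefore
\[ \lesssim\E\big[\,1+|w_1|\ ;\ |w_1|\ge R-4b\,\big]. \]
By Lemma \ref{unif} this decays exponentially in $R$, at a rate independent of $W$.

Hence there is $K_1$ such that, for $R=K_1L$, the trajectories considered in this step have $Q$-measure at most $C_We^{-(h+1)L}$.

\medskip\noindent\emph{Step 2: the crossing has length $O(L)$.}
Every remaining trajectory has a representative with $w_0=x$ and $|x|<K_1L$. The function $e^{-h|\cdot|}$ lies in $\ell^2(G)$, and $\|\mu^{*n}\|_2\le\rho^n$. By \eqref{e:decay} and the Cauchy--Schwarz inequality,
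\[ \P_x\big(\xi^+\in zV^+,\ w_no\notin zH^+\big)\le C_W\sum_g\mu^{*n}(x^{-1}g)\,e^{-h|z^{-1}g|}\le C_W\rho^n. \]
The same bound holds for the event that $\xi^-\in V^-$ and $w_{-n}o\notin H^-$. By stationarity and Lemma \ref{unif}, outside an event of probability $e^{-2n}$, the path $X_{[T_{-n},T_n]}$ can be cut into $2C_0n$ arcs of diameter at most $1$.

Take $n=\lceil K_2L\rceil$ with $K_2$ large, and sum these three bounds over the $\lesssim e^{hK_1L}$ choices of $x$. We conclude that, outside a set of $Q$-measure $C_We^{-(h+1)L}$, every trajectory in $E$ has the following property. There are points $y_0,\dots,y_N$, each within distance $1$ of the continuous path, such that
\[ y_0\in H^-,\qquad y_N\in zH^+,\qquad d(y_j,y_{j+1})\le1,\qquad N\le K_3L. \]

\medskip\noindent\emph{Step 3: the crossing passes near $o$ and $zo$.}
Choose $W>5b+bK_3/\e$. We have $\pi(y_0)<-W$, and $\pi(y_N)>-2b$ by Lemma \ref{disjoint}. Consecutive projections differ by at most $b$. So there is a run of consecutive points with projections in $[-W,-2b]$, over which $\pi$ increases by at least $W-4b$.

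Suppose that all points of this run were at distance at least $\lceil\e L\rceil$ from the axis. Then Proposition \ref{contr}(1) would give
\[ W-4b\le b\Big(\frac{N}{\e L}+1\Big), \]
contrary to the choice of $W$. So some $y_j$ lies within $\lceil\e L\rceil+W+b$ of $o$. The same argument applies at $zo$, with the axis $za$.

Put $r=2\e L$. For $L$ large, it follows from \eqref{e:QE} that
\begin{equation}\label{e:both}
Q\big(\text{the path meets }B(o,r)\text{ and }B(zo,r)\big)\ge C_W^{-1}e^{-hL}.
\end{equation}

\medskip\noindent\emph{Step 4: comparison with the Green function.}
Put $M=e^{C_0(1+r)}$. By Lemma \ref{unif}(1), a path which reaches $B(o,r)$ goes on to have an accepted trial at $1$ with probability at least $\theta/M$. By \eqref{e:rule}, the trajectories whose walk visits $1$ have $Q$-measure at most one. So the trajectories meeting $B(o,r)$ have $Q$-measure at most $M/\theta$.

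From a point $y\in B(o,r)$, the probability of reaching $B(zo,r)$ is at most
\[ M\,p(y,z)\le M^2p(o,z)\le M^2\Gr(z)/\theta, \]
by Lemma \ref{unif} and \eqref{e:pG}. Since $\Gr(z^{-1})=\Gr(z)$, the same bounds apply when the two balls are visited in the other order. The left side of \eqref{e:both} is therefore at most $2M^3\Gr(z)/\theta^2$. This gives
\[ \Gr(z)\ge C_W^{-1}e^{-(h+6C_0\e)L}, \]
and it suffices to take $\e<\delta/(6C_0)$.
\end{proof}

\section{Singularity}\label{s:sing}

We now prove the singularity statement in Theorem \ref{main}. Recall that $\nu$ is either singular or absolutely continuous. We assume the latter, so that the results of Section \ref{s:green} apply.

\subsection{Comparable metrics}

Since $h\ge4$, there is an element $\phi\in\Stab(\alpha)$ which is pseudo-Anosov on a component of $S\setminus\alpha$. It commutes with $D$. The attracting foliation on that component is stretched by $\phi$ and fixed by $D$. By \eqref{e:ker}, it follows that $|\phi^kD^m|\gtrsim k$, uniformly in $m$. In particular the limit $\kappa=\lim|\phi^k|/k$ is positive.

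\begin{lemma}\label{free}
If $|m|\le e^{k\kappa}$, then $|\phi^kD^m|\le k\kappa+o(k)$, uniformly in $m$.
\end{lemma}

\begin{proof}
For every curve $\eta$ and every $\xi\in\MF$, we have
\[ i(D^m\xi,\eta)\le i(\xi,\eta)+|m|\,i(\xi,\alpha)\,i(\alpha,\eta). \]
Summing over a finite filling collection of curves gives $\|D^m\xi\|_o\lesssim\|\xi\|_o+|m|\,i(\xi,\alpha)$. Since $i(\phi^k\xi,\alpha)=i(\xi,\alpha)$, it follows that
\[ \|D^m\phi^k\xi\|_o\lesssim\big(e^{|\phi^k|}+|m|\big)\|\xi\|_o. \]
Now apply \eqref{e:ker}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (singularity for comparable metrics)]
For every $m$ we have $\phi^{2k}=(\phi^kD^m)(\phi^kD^{-m})$. Lemma \ref{free} and Proposition \ref{low}, with $\delta=1/4$, give
\[ (\Gr*\Gr)(\phi^{2k})\ge\sum_{|m|\le e^{k\kappa}}\Gr(\phi^kD^m)\,\Gr(\phi^kD^{-m})\ge e^{-2hk\kappa+k\kappa/2-o(k)}. \]
On the other hand, for any constant $A>0$,
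\[ (\Gr*\Gr)(\phi^{2k})=\sum_{n\ge0}(n+1)\mu^{*n}(\phi^{2k})\le(Ak+1)\,\Gr(\phi^{2k})+\sum_{n>Ak}(n+1)\rho^n. \]
If $A$ is large, then Proposition \ref{upper} bounds the right side by $e^{-2hk\kappa+o(k)}$. The two estimates are incompatible for large $k$.
\end{proof}

\subsection{The Weil--Petersson metric}

Weil--Petersson Brownian motion can perform a very large twist in a short time, while the rest of the surface hardly changes. This contradicts the upper bound directly.

\begin{lemma}\label{wp}
For the Weil--Petersson metric, $\sum_{|m|\ge N}\Gr(D^m)\gtrsim1/N$.
\end{lemma}

\begin{proof}
Use coordinates $(\tau,s)$ near a point where only $\alpha$ is pinched, scaled so that they are defined for $|s|\le1$. Put $y=\operatorname{Im}\tau$. In this proof, time and gradients refer to the Weil--Petersson metric itself.

The metric is K\"ahler. So $\tau$ and $s$ are harmonic, and $\tau(X_t)$ is a time change of planar Brownian motion. By \eqref{e:models} we have $|\nabla y|^2\asymp y^3$ and $|\nabla s|\lesssim1$. For large $y$ this gives
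\begin{equation}\label{e:lap}
\Delta(1/y)\asymp1,\quad -\Delta\sqrt y\asymp y^{3/2},\quad 0\le\Delta|s|^2\lesssim1,\quad \big|\Delta(y|s|^2)\big|\lesssim y^{3/2}.
\end{equation}

By the first estimate, the expected exit time from $\Omega=\{y>y_0,\ |s|<1\}$ is $\lesssim1/y_0$. The same bound then holds for the mean square displacement of $s$ at the exit time. Fix $y_0$ so large that, from any point of $\Omega$ with $|s|\le1/2$, the path exits through $\{|s|=1\}$ with probability at most $1/4$.

Next, by \eqref{e:lap}, the function
\[ u=y(1-4|s|^2)-A\sqrt y-y_0 \]
is subharmonic on $\Omega$ if $A$ is large. Fix a point $x_1\in\Omega$ with $s=0$ and $u(x_1)>0$. For large $N$, consider the region $\{y_0<y<2N+y_0,\ |s|<1/2\}$. On its top face $u\le2N$, and on the rest of its boundary $u\le0$. So the path from $x_1$ reaches the top face with probability at least $u(x_1)/2N$.

Planar Brownian motion started at height $2N+y_0$ hits the line $y=y_0$ in a Cauchy distribution of scale $2N$. It lands in $\{|\operatorname{Re}\tau|\ge2N\}$ with probability at least $1/2$. So from the top face, our path leaves $\Omega$ at a point with $y=y_0$ and $|\operatorname{Re}\tau|\ge2N$ with probability at least $1/4$.

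If $m=\lfloor\operatorname{Re}\tau\rfloor$, then $D^{-m}$ takes this exit point into a fixed compact set. The path therefore goes on to hit $D^mF$ with probability bounded below. Hence
\[ \sum_{|m|\ge N}p(x_1,D^m)\gtrsim1/N. \]
Harnack's inequality between $x_1$ and $o$, together with \eqref{e:pG}, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (singularity for the Weil--Petersson metric)]
If the curve $\eta$ crosses $\alpha$, then $i(D^m\eta,\eta)\ge|m|$. So $e^{|D^m|}\gtrsim|m|$, and Proposition \ref{upper} gives
\[ \sum_{|m|\ge N}\Gr(D^m)\lesssim N^{1-h}. \]
Since $h\ge4$, this contradicts Lemma \ref{wp}.
\end{proof}

\section{Hausdorff dimension}\label{s:dim}

We now prove Theorem \ref{dichotomy}. By Proposition \ref{conv} and Section \ref{s:sing}, this will also complete the proof of Theorem \ref{main}. The idea is that singularity saves a large constant factor in the count of orbit points over a long block of a typical geodesic. The ergodic theorem repeats this saving on a definite proportion of the blocks.

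Let $\mu$ be as in Section \ref{s:rw}, and suppose that $\nu$ is singular. Choose a compact set $K\subset\UE$ with $\nu(K)>0$ and $\lambda(K)=0$.

\subsection{Good heights}

\begin{lemma}\label{good}
There is a constant $A$ such that, almost surely, the following holds for a set $\Sigma$ of non-negative integers of lower density at least $9/10$. For every $s\in\Sigma$ there is $g_s\in G$ with
\[ d(g_so,\gamma(s))\le A\qquad\text{and}\qquad g_s^{-1}\xi^+\in K. \]
\end{lemma}

\begin{proof}
Choose $R$ so that the event $\{\xi^+\in K,\ d(o,\gamma)\le R\}$ has positive probability. Let $n_1<n_2<\cdots$ be the positive times at which $w_n^{-1}\xi^+\in K$ and $d(w_no,\gamma)\le R$. By ergodicity $n_j$ grows linearly in $j$, and by \eqref{e:height} so does $\beta(w_{n_j})$.

Let $Y_j$ be the sum of $|w_{n-1}^{-1}w_n|$ over $n_j<n\le n_{j+1}$. It bounds the length of the interval between $\beta(w_{n_j})$ and $\beta(w_{n_{j+1}})$. By Kac's formula, $Y_j$ is integrable for the induced transformation. So the averages of $Y_j\mathbf{1}_{\{Y_j>W\}}$ converge almost surely to a constant, which tends to zero as $W\to\infty$.

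The intervals above cover a half-line. Hence, for $W$ large, the integers within $W$ of some $\beta(w_{n_j})$ have lower density at least $9/10$. For such an integer $s$ we take $g_s=w_{n_j}$, and we put $A=W+2R$.
\end{proof}

\subsection{Proof of Theorem \ref{dichotomy}}

For a positive integer $t$, put $\delta_t=e^{-ht}\,\#N_t(K,2A)$. By Lemma \ref{count}, $\delta_t\to0$. We take $t$ so large that $\delta_t\le1$, and fix it below.

Consider a typical sample path, and let $k$ be sufficiently large, depending on the path. At least $kt/2$ integers $s\in[0,kt)$ have both $s$ and $s+t$ in $\Sigma$. So there is an integer $q\in[0,t)$ such that the set
\[ I=\Sigma\cap\{q,q+t,\dots,q+kt\}=\{s_0<s_1<\dots<s_p\} \]
has at least $k/2$ indices $j$ with $s_j-s_{j-1}=t$.

Put $s=s_p$ and $g=g_s$. Write $g=u_0u_1\cdots u_p$, where $u_0=g_{s_0}$ and $u_j=g_{s_{j-1}}^{-1}g_{s_j}$. Once $k\ge A+d(o,\gamma(0))$, we have
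\begin{equation}\label{e:constraints}
\begin{gathered}
|g|\le s+k,\qquad |u_0|\le s_0+k,\qquad |u_j|\le s_j-s_{j-1}+2A,\\
u_j\in N_t(K,2A)\quad\text{whenever }s_j-s_{j-1}=t.
\end{gathered}
\end{equation}
The last condition is witnessed by the point $g_{s_{j-1}}^{-1}\xi^+$ of $K$. Moreover, $\|\xi^+\|_{go}\le e^{A-s}$.

Let $\mathcal{A}_k$ be the set of all pairs $(g,s)$ which arise from some $q$, some set $I\subset\{q,\dots,q+kt\}$ with at least $k/2$ gaps equal to $t$, and some elements $u_j$ satisfying \eqref{e:constraints}. This set does not depend on the sample path.

There are at most $t\,2^{k+1}$ choices for $(q,I)$. By Lemma \ref{count}, each gives at most $C^{k+1}e^{hk}\delta_t^{k/2}e^{hs}$ elements $g$, where $C$ is independent of $t$ and $k$. Fix $t$ so that $2Ce^h\delta_t^{1/2}\le e^{-1}$. Then
\begin{equation}\label{e:sum}
\sum_{(g,s)\in\mathcal{A}_k}e^{-hs}\lesssim e^{-k}.
\end{equation}
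We have shown that $\nu$-almost every point lies, for all large $k$, in the set
\[ E_k=\bigcup_{(g,s)\in\mathcal{A}_k}\{\xi:\ \|\xi\|_{go}\le e^{A-s}\}. \]

Put $r_k=e^{-5kt}$. For $(g,s)\in\mathcal{A}_k$ we have $r_k\le e^{-2s-k}$, and the function $\|\cdot\|_{go}$ has Lipschitz constant $\lesssim e^{s+k}$. So $\|\cdot\|_{go}\lesssim e^{-s}$ on the $r_k$-neighbourhood of the corresponding piece of $E_k$. By \eqref{e:conf} we have $\int\|\xi\|_{go}^{-h}\,d\lambda=1$, and so this neighbourhood has measure $\lesssim e^{-hs}$.

By \eqref{e:sum}, the $r_k$-neighbourhood of $E_k$ has measure $\lesssim e^{-k}$. Hence $E_k$ can be covered by
\[ \lesssim e^{-k}\,r_k^{-(h-1)}=r_k^{-(h-1)+1/(5t)} \]
balls of radius $2r_k$. The set $\bigcup_n\bigcap_{k\ge n}E_k$ has full $\nu$-measure, and its Hausdorff dimension is at most $h-1-1/(5t)$. \qed

\end{document}
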